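\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\beta_{\mathrm{dyn}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
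\DeclareMathOperator{\artanh}{artanh}

\title[Simulated annealing for multi-species spin glasses]{Simulated annealing reaches the dynamical temperature of multi-species spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Glauber dynamics of mean-field multi-species spin glasses with $\pm1$ spins and no external field. The covariance function need not be convex. We prove that simulated annealing stays within relative entropy $o(N)$ of the Gibbs measure all the way down to the dynamical temperature predicted in physics. For any given precision per spin, a linear number of updates suffices. The threshold is sharp: at almost every temperature between the dynamical and the static transitions, every schedule of linear length misses the Gibbs measure by an extensive amount. The main step is to show that the TAP equations hold out of equilibrium whenever the entropy production is small.
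\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider spin glasses whose $\pm1$ spins come in $D\ge1$ species. The set $\{1,\dots,N\}$ is partitioned into $I_1,\dots,I_D$, with $|I_d|/N\to\lambda_d\in(0,1)$, and $d(i)$ stands for the species of the site $i$. The overlap of $x,y\in\R^N$ is
\[
R(x,y)=(R_d(x,y))_{d\le D},\qquad R_d(x,y)=\frac1N\sum_{i\in I_d}x_iy_i .
\]
The model is specified by a nonzero polynomial
\[
\xi(r)=\sum_{p=2}^{p_0}\frac1{p!}\sum_{d_1,\dots,d_p\le D}a_{d_1\dots d_p}\,r_{d_1}\cdots r_{d_p}
\]
with symmetric nonnegative coefficients. \emph{We do not assume that $\xi$ is convex.} We write $\xi_d$ and $\xi_{dd'}$ for its partial derivatives. Given a standard Gaussian vector $g=(g_{i_1\dots i_p})$, the Hamiltonian is
\begin{equation}\label{e.H}
H(x)=\sum_{p=2}^{p_0}N^{-\frac{p-1}2}\sum_{i_1<\dots<i_p}\sqrt{a_{d(i_1)\dots d(i_p)}}\;g_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p},
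\end{equation}
so that $\E[H(\si)H(\si')]=N\xi(R(\si,\si'))+O(1)$ on $\{\pm1\}^N$. The Gibbs measure is $\mu_\beta(\si)=e^{\beta H(\si)}/Z_N(\beta)$.

The equilibrium free energy of these models is now understood. For convex $\xi$, Chen, Issa and Mourrat \cite{CIM} expressed it as an optimization over martingales, in a form inspired by the analysis of algorithms. The convexity assumption has since been removed \cite{CIM2,BM,CHI}. Here we ask whether the system can actually reach this equilibrium.

A \emph{schedule} is a bounded measurable function $t\mapsto\beta_t\ge0$. It defines \emph{simulated annealing} $(\si(t))_{t\ge0}$ as follows. The configuration $\si(0)$ is uniform, and each site carries a Poisson clock of rate one. When the clock of $i$ rings at time $t$, the spin $\si_i$ is resampled with mean $\tanh(\beta_t\partial_iH(\si))$. A run of duration $T$ thus makes about $TN$ updates. We denote by $p_t$ the law of $\si(t)$ given $g$, and by $\KL$ the relative entropy.

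Physics predicts that slow annealing keeps the system in equilibrium down to a \emph{dynamical} temperature \cite{KT,KZ}. To define it, let $Z$ be a standard Gaussian and set
\begin{equation}\label{e.Psi}
\phi(\gamma)=\E\tanh(\gamma+\sqrt\gamma Z),\qquad \Psi_\beta(q)=\big(\lambda_d\,\phi(\beta^2\xi_d(q))\big)_{d\le D}.
\end{equation}
The map $\Psi_\beta$ sends $\prod_d[0,\lambda_d]$ to itself and is increasing in $q$ and in $\beta$. Hence it has a largest fixed point $q^+(\beta)$, which increases with $\beta$. We set
\[
\bd=\sup\{\beta\ge0:\ q^+(\beta)=0\}\in(0,\infty).
\]

\begin{theorem}[Annealing stays in equilibrium]\label{t.main}
Let $\beta\le\bd$, let $T_N\to\infty$ with $T_N=o(\log N)$, and let $\beta_t=\beta t/T_N$. Then
\[
\lim_{N\to\infty}\ \sup_{t\le T_N}\ \frac1N\,\E\KL(p_t\,|\,\mu_{\beta_t})=0,
\]
and $N^{-1}\E H(\si(t))-\beta_t\xi(\lambda)\to0$ uniformly over $t\le T_N$.
\end{theorem}

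The divergence of $T_N$ can be arbitrarily slow. By a diagonal argument, for every $\eps>0$ there is therefore a duration $T$, independent of $N$, which achieves a relative entropy of at most $\eps N$ for all large $N$. The theorem also implies that every property which fails with exponentially small probability at equilibrium holds with high probability for $\si(t)$.

Let $\beta_c$ denote the static critical point, that is, the largest number such that $N^{-1}\E\log Z_N(\beta)\to\log2+\beta^2\xi(\lambda)/2$ for all $\beta<\beta_c$. The proof of Theorem~\ref{t.main} shows that $\bd\le\beta_c$.

\begin{theorem}[The threshold is sharp]\label{t.sharp}
For almost every $\beta\in(\bd,\beta_c)$ there is $c_\beta>0$ such that, for every $T<\infty$ and every schedule on $[0,T]$,
\[
\liminf_{N\to\infty}\ \frac1N\,\E\KL(p_T\,|\,\mu_\beta)\ge c_\beta .
\]
\end{theorem}

For the bipartite model $\xi(r)=r_1r_2$, we have $\bd=(\lambda_1\lambda_2)^{-1/4}$. For the pure model $\xi(r)=r^p$, the two thresholds are far apart: as $p\to\infty$, we have $\bd\sim\sqrt{2\log p/p}$ while $\beta_c\to\sqrt{2\log2}$, see for instance \cite{EA}. To our knowledge, both theorems are new even for the pure $p$-spin model with a single species.

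\bigskip

\noindent\textbf{Conjecture.}
Theorem~\ref{t.main} concerns the relative entropy per spin. It does not bound a mixing time, and it does not show that $p_t$ is close to $\mu_{\beta_t}$ in total variation or in a transport distance. We conjecture that for $\beta<\bd$, the two measures can also be coupled at Hamming distance $o(N)$.

\bigskip

\noindent\textbf{Proof ideas.}
The relative entropy can only grow through the lag between the energy of $\si(t)$ and the equilibrium energy. The danger is that a small lag creates entropy, which in turn creates a larger lag. This feedback is usually controlled by a functional inequality, but none is available near $\bd$. We show instead that a state close to equilibrium has no lag at all once it has relaxed.

At most times, the entropy production per spin is small. At such times the dynamics acts as a self-adjoint semigroup on a limiting space of vector fields. The configuration $\si$ then has a well-defined persistent part $m$, with self-overlap $q$. Our key result, Proposition~\ref{p.TAP}, states that $m$ solves the TAP equations \cite{TAP}, and that the local fields are conditionally Gaussian. It holds at any temperature and at any distance from equilibrium. The proof is a Gaussian integration by parts along the trajectory, in a direction which is nearly orthogonal to the whole past.

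If the state is close to equilibrium, the Gaussian description forces $q$ to be close to a fixed point of $\Psi_\beta$. For $\beta<\bd$, this means that $q$ is small. Since $0$ is an isolated solution of the TAP equations, we get $q=0$, and then the energy is exactly that of equilibrium.

For $\beta>\bd$, a configuration close to equilibrium reveals a TAP solution at which the Hessian has a spectral gap. By branching the dynamics at a suitable time, we would obtain many such solutions at a small mutual distance, and the gap forbids this.

\bigskip

\noindent\textbf{Related works.}
The dynamical transition was predicted by Kirkpatrick and Thirumalai \cite{KT}, from mean-field equations in which the fluctuation--dissipation relation plays a central role. On bounded time intervals, such equations are rigorous \cite{BG,Gru,DGPZ}. For spherical models, their long-time behavior was analyzed at small $\beta$ in \cite{DGM}. We do not use these equations, but Lemma~\ref{l.FDT} is a form of the fluctuation--dissipation relation.

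Fast mixing at sufficiently high temperature was proved in \cite{EKZ,ABXY,AJKPV}. El Alaoui, Montanari and Sellke \cite{AMS} built a sampler based on stochastic localization, accurate in Wasserstein distance, and pointed to the dynamical temperature as the natural limit for efficient sampling. Their algorithm covers the whole high-temperature phase of the Sherrington--Kirkpatrick model, thanks to \cite{Cel}. For spherical models, guarantees in total variation were obtained in \cite{HMP}, and in \cite{HMRW} for annealed Langevin dynamics. These notions of accuracy differ from ours, and total variation is much finer. However, the localization method needs a fixed-point equation to remain well behaved when a signal of arbitrary strength is added. This stops it short of $\bd$ when the transition is discontinuous. In the other direction, shattering of the pure Ising model for large $p$ was proved in \cite{GJK,EA}.

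Several ideas used below come from earlier work. The relative entropy was used as a Lyapunov function by Holley \cite{Hol}, and states with small entropy production were studied as an algorithmic tool in \cite{LMRRW}. Lemma~\ref{l.grad} is a Bakry--\'Emery computation. The uniform control of the spectrum in Lemma~\ref{l.spec} follows an idea of Subag \cite{Sub}. The proof of Theorem~\ref{t.sharp} uses an iteration going back to Bolthausen \cite{Bol}, together with two ideas of Huang and Sellke: branching an algorithm \cite{HSbranch}, and the inaccessibility of stable local optima \cite{HSwell}.

\bigskip

\noindent\textbf{Organization of the paper.}
Section~\ref{s.static} collects static estimates, and Section~\ref{s.dyn} contains estimates on the dynamics. We derive the TAP equations in Section~\ref{s.TAP}. Theorems~\ref{t.main} and~\ref{t.sharp} are proved in Sections~\ref{s.main} and~\ref{s.sharp} respectively.

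\section{Properties of the Hamiltonian and of the planted measure}\label{s.static}

Throughout, constants may depend on $\xi$, on $\lambda$, and on a bound for the inverse temperatures involved. A vector indexed by species acts on $\R^N$ coordinatewise.

\subsection{Derivatives of the Hamiltonian}
We write $H(x)=g\cdot v(x)$ and $v_i=\partial_iv$. Let $x,y\in[-1,1]^N$, $i\in I_d$, $j\in I_{d'}$, and $R=R(x,y)$. Expanding \eqref{e.H} gives
\begin{align}
v(x)\cdot v_j(y)&=\xi_{d'}(R)\,x_j+O(N^{-1}),\label{e.cov1}\\
v_i(x)\cdot v_j(y)&=\1_{i=j}\big(\xi_d(R)+O(N^{-1})\big)+N^{-1}\xi_{dd'}(R)\,y_ix_j+O(N^{-2}).\label{e.cov2}
\end{align}
The errors are polynomials of bounded degree, so these expansions can be differentiated along segments of the cube. By \eqref{e.cov2}, the Gram matrix of $(v_i(x))_{i\le N}$ has bounded operator norm. We set
\[
K=\sup_{x\in[-1,1]^N}\Big(N^{-1/2}|\nabla H(x)|+\|\nabla^2H(x)\|+N^{1/2}\|\nabla^3H(x)\|\Big),
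\]
with the norms of multilinear forms. By multilinearity, the supremum is reached at a corner. A derivative of order $k\le3$ in unit directions has variance $O(N^{1-k})$. A union bound over corners and over a net of directions thus yields $K_0$ such that $\P(K>u)\le e^{-cu^2N}$ for $u\ge K_0$. We let $\cG$ be the convex set $\{g:K\le K_0\}$. All the quantities below have moments bounded by polynomials in $N$ and $K$. The complement of $\cG$ is therefore negligible, and we omit its contribution.

For $w\in(0,\infty)^N$, let $\Lambda(x,w)$ be the diagonal matrix with entries
\[
\Lambda_i(x,w)=\frac1{w_i}+\beta^2\sum_{d'}\xi_{d(i)d'}(R(x,x))\,R_{d'}(w,\1).
\]

\begin{lemma}[Spectrum of the Hessian]\label{l.spec}
Let $\beta\ge0$ and $a\in(0,1)$.
\begin{enumerate}
\item For deterministic $w\in[a,2]^N$, the largest eigenvalue of $\beta\nabla^2H(0)-\Lambda(0,w)$ is at most $o(1)$ in probability.
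\item For every $\eps>0$ there is an integer $k$ such that the following holds with probability tending to one. For all $x\in[-1,1]^N$ and $w\in[a,2]^N$, the sum of the $k$ largest eigenvalues of $\beta\nabla^2H(x)-\Lambda(x,w)$ is at most $\eps k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$ and $w$, and write $A=\nabla^2\xi(R(x,x))$ and $M=\beta\nabla^2H(x)-\Lambda(x,w)$. For a probability vector $\rho\in\R_+^D$, let $U=\{u:R(u,u)=\rho,\ R(u,x)=0\}$. We claim that $\E\sup_{u\in U}u\cdot Mu\le0$.

Adding independent terms with repeated indices to \eqref{e.H} produces a field $\tilde H$ whose covariance is exactly $N\xi(R)$. By Jensen's inequality, we may replace $H$ with $\tilde H$. On $U$, the process $u\cdot\nabla^2\tilde H(x)u$ has covariance $2N\,r\cdot Ar$, where $r=R(u,u')$. Since $A$ and $\rho-r$ have nonnegative entries, its increments have variance
\[
4N(\rho\cdot A\rho-r\cdot Ar)\le 8N\,A\rho\cdot(\rho-r).
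\]
The right side is the variance of the increments of $2\sum_i(A\rho)_{d(i)}^{1/2}Z_iu_i$, with $Z_i$ independent standard Gaussians. The claim follows from the Sudakov--Fernique inequality, together with the bound
\[
2\beta(A\rho)_{d(i)}^{1/2}Z_iu_i\le u_i^2/w_i+\beta^2(A\rho)_{d(i)}w_iZ_i^2,
\]
since the right side sums in expectation to $u\cdot\Lambda(x,w)u$.

By Gaussian concentration and a net in $\rho$, the top eigenvalue of $M$ restricted to $\{u:R(u,x)=0\}$ has a positive part which tends to zero in $L^1$, uniformly in $(x,w)$. For $x=0$, this is (1).

This subspace has codimension at most $D$. By interlacing, the sum of the $k$ largest eigenvalues of $M$ has mean at most $C+o(1)$, with $C$ independent of $k$. The linear map $g\mapsto\nabla^2H(x)$ has norm $O(N^{-1/2})$ for the Frobenius norm, so this sum is $C\sqrt{k/N}$-Lipschitz in $g$. For large $k$, it thus exceeds $\eps k/2$ with probability at most $e^{-c\eps^2kN}$. On $\cG$, the matrix $M$ is Lipschitz in $(x,w)$ for the supremum norm. A union bound over a net of size $C(\eps,a)^N$ gives (2), provided that $k$ is large enough.
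\end{proof}

\subsection{The fixed-point equation}
We use the classical identities
\[
\phi(\gamma)=\E\tanh^2(\gamma+\sqrt\gamma Z),\qquad \phi'(\gamma)=\E\big[(1-\tanh^2(\gamma+\sqrt\gamma Z))^2\big].
\]
We call $\beta$ \emph{stable} if the Jacobian of $\Psi_\beta$ at $q^+(\beta)$ has spectral radius less than $1$. The Onsager coefficient is
\[
b_d(q)=\sum_{d'}\xi_{dd'}(q)(\lambda_{d'}-q_{d'}).
\]

\begin{lemma}[Stability]\label{l.stable}
Every $\beta<\bd$ and almost every $\beta>\bd$ is stable.
\end{lemma}

\begin{proof}
The set $\mathcal S=\{d:q_d^+(\beta)>0\}$ is constant on each of finitely many intervals. Take $\beta$ in the interior of one of them, at a point where the monotone map $q^+$ is differentiable. For $d\notin\mathcal S$ we have $\xi_d(q^+)=0$, and hence $\xi_{dd'}(q^+)=0$ for $d'\in\mathcal S$. The Jacobian $J$ is thus block diagonal.

On the block $\mathcal S$, differentiating $q^+=\Psi_\beta(q^+)$ shows that $\dot q^+-J\dot q^+$ has positive entries. As $\dot q^+\ge0$, this block has spectral radius less than $1$. Suppose that the other block has spectral radius at least $1$. At a slightly larger $\beta'$, the radius exceeds $1$. If $y$ is a corresponding Perron vector, then $q=q^+(\beta')+\eps y$ satisfies $\Psi_{\beta'}(q)\ge q$ for small $\eps$. Iterating $\Psi_{\beta'}$ from $q$ contradicts the maximality of $q^+(\beta')$.
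\end{proof}

\begin{lemma}[Gap]\label{l.gap}
Let $\beta$ be stable, $q=q^+(\beta)$, and $\chi_d=\lambda_d\phi'(\beta^2\xi_d(q))$. There are $c,\eps_0>0$ with the following property. Let $a\in(0,1)$, $x\in[-1,1]^N$ and $w^0\in[a,1]^N$ be such that $R(x,x)$, $R(w^0,\1)$ and $R(w^0,w^0)$ are within $\eps_0$ of $q$, $\lambda-q$ and $\chi$ respectively. Then some $w\in[a,2]^N$ satisfies
\[
\Lambda_i(x,w)\le 1/w_i^0+\beta^2b_{d(i)}(q)-c\qquad\text{for all }i.
\]
The constants are uniform over $\beta\le\beta_1$, for each $\beta_1<\bd$.
\end{lemma}

\begin{proof}
By stability, there is $u\in(0,1]^D$ such that $u_d>\beta^2\sum_{d'}\xi_{dd'}(q)\chi_{d'}u_{d'}$ for all $d$. If $\beta\le\beta_1<\bd$, the vector chosen for $\beta_1$ works. For $\eta\le1/2$, define $w$ by $1/w_i=1/w_i^0-\eta u_{d(i)}$. Then $w_i=w_i^0+\eta u_{d(i)}(w_i^0)^2+O(\eta^2)$, so that for $i\in I_d$,
\[
\Lambda_i(x,w)-\frac1{w_i^0}-\beta^2b_d(q)=-\eta\Big(u_d-\beta^2\sum_{d'}\xi_{dd'}(q)\chi_{d'}u_{d'}\Big)+O(\eta^2+\eps_0).
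\]
We choose $\eta$ and then $\eps_0$ small.
\end{proof}

\subsection{The planted measure}
Let $Q_\beta$ be the law of $(g,\si)$ under which $\si$ is uniform and $g-\beta v(\si)$ is an independent standard Gaussian vector. The quantity $\mathsf v_N=|v(\si)|^2/N$ does not depend on $\si$, and tends to $\xi(\lambda)$. We enlarge $K_0$ so that $\cG^c$ is also exponentially unlikely under $Q_\beta$. We define
\begin{align}
\kappa_N(t,\beta)&=N^{-1}\KL\big(\mathrm{Law}(g,\si(t))\,\big|\,Q_\beta\big)\notag\\
&=N^{-1}\E\big[\log(2^Np_t(\si(t)))-\beta H(\si(t))\big]+\beta^2\mathsf v_N/2 .\label{e.kappa}
\end{align}
Comparing with the definition of $\mu_\beta$, we find
\begin{equation}\label{e.KLkappa}
N^{-1}\E\KL(p_t\,|\,\mu_\beta)=\kappa_N(t,\beta)-\big(\log2+\beta^2\mathsf v_N/2-N^{-1}\E\log Z_N(\beta)\big).
\end{equation}
The last bracket is nonnegative by Jensen's inequality, and it tends to zero for $\beta<\beta_c$.

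The model is invariant in law under flipping the sign of any spin, so $\si(t)$ is uniform after averaging over $g$. We can thus apply Talagrand's transport inequality \cite{Tal} conditionally on $\si$. If $F(g,\si)$ is $\ell/\sqrt N$-Lipschitz in $g$ on $\cG$, this gives
\begin{equation}\label{e.transport}
\big|\E F(g,\si(t))-\E_{Q_\beta}F\big|\le\ell\sqrt{2\kappa_N(t,\beta)}+o(1).
\end{equation}

\section{Properties of the dynamics}\label{s.dyn}

For a function $F$ on $\{\pm1\}^N$, let $\sD_jF$ be half the difference between its values at $\si_j=1$ and at $\si_j=-1$. We write $h=\nabla H(\si)$ and $\tau_j=\tanh(\beta h_j)$. Neither $h_j$ nor $\tau_j$ depends on $\si_j$. At inverse temperature $\beta$, the generator is
\[
LF=\sum_j(\tau_j-\si_j)\,\sD_jF .
\]
We set $P_{s,t}F(\si)=\E[F(\si(t))\mid g,\ \si(s)=\si]$.

\begin{lemma}[Gradient bound]\label{l.grad}
On $\cG$, we have $|\sD P_{s,t}F|^2\le e^{C(t-s)}P_{s,t}|\sD F|^2$. If $|\sD F|^2\le\alpha$ everywhere, then
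\[
\Var(F(\si(t))\mid g,\si(s))\le e^{C(t-s+1)}\alpha,\qquad \Var(F(\si(t))\mid g)\le e^{C(t+1)}\alpha .
\]
\end{lemma}

\begin{proof}
Let $G$ be a function on $\{\pm1\}^N$, and $G_i=\sD_iG$. Direct computations give
\begin{gather*}
L(G^2)-2G\,LG=2\sum_j(1-\si_j\tau_j)G_j^2,\\
\sD_iLG=LG_i-G_i+\sum_j(\sD_i\tau_j)(G_j-2\si_i\sD_jG_i).
\end{gather*}
Therefore $L|\sD G|^2-2\,\sD G\cdot\sD LG$ is at least
\begin{equation}\label{e.gamma2}
2\sum_{i,j}(1-\si_j\tau_j)(\sD_jG_i)^2-2\sum_{i,j}(\sD_i\tau_j)G_iG_j+4\sum_{i,j}\si_i(\sD_i\tau_j)G_i\,\sD_jG_i .
\end{equation}
Let $J=\nabla^2H(\si)$. On $\cG$ we have $\sum_jJ_{ij}^2\le K_0^2$, and
\[
\sD_i\tau_j=\beta(1-\tau_j^2)J_{ij}+O(J_{ij}^2),\qquad |\sD_i\tau_j|\le C|J_{ij}|(1-|\tau_j|).
\]
By the first relation and the Schur test, the matrix $(\sD_i\tau_j)$ has bounded norm. By the second, the last sum in \eqref{e.gamma2} is absorbed by the first, up to $C|\sD G|^2$. Hence \eqref{e.gamma2} is at least $-C|\sD G|^2$. The gradient bound follows by differentiating $u\mapsto P_{s,u}|\sD P_{u,t}F|^2$.

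The martingale $P_{u,t}F(\si(u))$ has bracket at most $4\int|\sD P_{u,t}F|^2\,\d u$, which gives the first variance bound. For the second, we also use the Poincar\'e inequality for the uniform law of $\si(0)$.
\end{proof}

We write $(j,u)$ for a ring of the clock of $j$ at time $u$, and $\eps_j(u)=\si_j(u)-\tau_j(u)$, where $\si_j(u)$ is the new spin. The gradient in $g$ of the log-likelihood of the trajectory on $(s,t]$ is the martingale
\[
S_{s,t}=\sum_{(j,u):\,s<u\le t}\beta_u\,\eps_j(u)\,v_j(\si(u)).
\]
In particular,
\begin{equation}\label{e.score}
\nabla_gP_{s,t}F=\E[\nabla_gF+F\,S_{s,t}\mid g,\si(s)].
\end{equation}
By \eqref{e.cov2}, for every unit vector $y$,
\begin{equation}\label{e.scorebound}
\E[(y\cdot S_{s,t})^2\mid g,\si(s)]\le C(t-s),\qquad \E[|S_{s,t}|^2\mid g,\si(s)]\le CN(t-s).
\end{equation}

\begin{definition}[Regular fields]
A \emph{regular field} is a sequence of maps $V=V_N(g,\si)\in\R^N$, continuously differentiable in $g$, such that
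\[
N^{-1/2}|V|+\|\sD V\|+\|\nabla_gV\|
\]
is bounded by a constant on $\cG$, and by a polynomial in $N$ and $K$ everywhere. Here $\|\cdot\|$ is the operator norm.
\end{definition}

We usually omit the argument $g$. The field $\si$ and the indicators $\1_{I_d}$ are regular.

\begin{lemma}[Operations on regular fields]\label{l.regular}
\leavevmode
\begin{enumerate}
\item Regularity is preserved by each of the following operations: applying coordinatewise, to finitely many fields, a function with bounded first and second derivatives on their range; mapping a field $V$ with values in $[-1,1]^N$ to $\nabla H(V)$; applying $P_{s,t}$ with $t-s$ bounded.
\item If $V$ and $W$ are regular and $t=o(\log N)$, then $R_d(V,W)$ evaluated at $(g,\si(t))$ has variance at most $e^{C(t+1)}/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a coordinatewise function $f$, the chain rule for $\sD_jf(V_i)$ has a remainder $O(|\sD_jV_i|^2)$. This matrix has bounded row and column sums, hence bounded norm. Similarly, $\sD_j\nabla H(V)-\nabla^2H(V)\sD_jV$ has norm $O(N^{-1/2})$ for each $j$. The derivatives in $g$ are controlled by the ordinary chain rule and \eqref{e.cov2}. For $P_{s,t}$, we apply Lemma~\ref{l.grad}, \eqref{e.score} and \eqref{e.scorebound} to $F=y\cdot V$, with $y$ a unit vector. Since $S_{s,t}$ is centered, the last term of \eqref{e.score} is a covariance.

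For (2), the function $F=R_d(V,W)$ satisfies $|\sD F|^2+|\nabla_gF|^2\le C/N$ on $\cG$. Lemma~\ref{l.grad} bounds its variance given $g$. By \eqref{e.score} and \eqref{e.scorebound}, we also have $|\nabla_g\E[F\mid g]|^2\le e^{C(t+1)}/N$ on $\cG$. We conclude with the Gaussian Poincar\'e inequality.
\end{proof}

Let $\theta_j(t)$ be the conditional mean of $\si_j(t)$ given $g$ and the other spins at time $t$. We measure the failure of local equilibrium by
\[
\delta_N(t)^2=\frac1N\sum_j\E\big[(\theta_j(t)-\tau_j(t))^2\big].
\]

\begin{lemma}[Entropy production]\label{l.entropy}
For a differentiable schedule,
\[
\frac{\d}{\d t}\kappa_N(t,\beta_t)\le\dot\beta_t\big(\beta_t\mathsf v_N-N^{-1}\E H(\si(t))\big)-\delta_N(t)^2 .
\]
\end{lemma}

\begin{proof}
The first term is the derivative of \eqref{e.kappa} in $\beta$. The updates of the site $j$ decrease $\KL(p_t\,|\,\mu_\beta)$ at a rate equal to the mean symmetrized relative entropy between the spin laws with means $\theta_j$ and $\tau_j$. By Pinsker's inequality, this is at least the mean of $(\theta_j-\tau_j)^2$.
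\end{proof}

\section{TAP equations out of equilibrium}\label{s.TAP}

\begin{definition}[Stationary sequence]
A \emph{stationary sequence} at inverse temperature $\beta$ consists of uniformly bounded schedules and of times $t_N=o(\log N)$, indexed by a subsequence of integers $N$, such that for every $T<\infty$,
\[
\sup_{s\le T}|\beta_{t_N+s}-\beta|\to0,\qquad \delta_N(t_N)\to0,\qquad\int_0^T\delta_N(t_N+s)^2\,\d s\to0 .
\]
\end{definition}

We fix such a sequence, and shift time so that $t_N$ becomes $0$. Limits in $N$ are taken along a fixed nonprincipal ultrafilter. Let $P_t=e^{tL}$ be the semigroup at inverse temperature $\beta$. By Duhamel's formula and Lemma~\ref{l.grad}, replacing $P_{s,t}$ with $P_{t-s}$, for $0\le s\le t\le T$, changes a regular field by $o(\sqrt N)$ on $\cG$. We make this replacement freely.

\subsection{The limit semigroup}
For regular fields, we set
\[
\la V,W\ra_d=\lim\E\,R_d(V,W)(g,\si(0)),\qquad\la V,W\ra=\sum_d\la V,W\ra_d .
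\]
Let $\cH$ be the Hilbert space obtained by taking the quotient by null fields and completing. Coordinatewise Lipschitz functions act on $\cH$ by continuity. So does $\nabla H$, on limits of regular fields with values in $[-1,1]^N$. Elements $V^1,\dots,V^k$ of $\cH$ have a joint law for each species, defined by
\[
\E_d\,f(V^1,\dots,V^k)=\lambda_d^{-1}\la f(V^1,\dots,V^k),\1\ra_d .
\]
This law describes their coordinates at a uniformly chosen site of $I_d$. We denote by $\si'$ a second continuation of the dynamics from $(g,\si(0))$, conditionally independent of $\si$.

\begin{lemma}[Limit semigroup]\label{l.semigroup}
\leavevmode
\begin{enumerate}
\item The operators $P_t$ induce a strongly continuous semigroup of self-adjoint contractions on $\cH$, which commute with multiplication by $\1_{I_d}$.
\item For regular $V,W$ and $0\le s\le t$, we have in probability
\begin{align*}
R_d\big(V(\si(s)),W(\si(t))\big)&\to\la V,P_{t-s}W\ra_d,\\
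R_d\big(V(\si(s)),W(\si'(t))\big)&\to\la V,P_{t+s}W\ra_d .
\end{align*}
\item The set of vectors invariant under $(P_t)$ is preserved by coordinatewise Lipschitz functions and by $\nabla H$.
\item If $W$ is invariant and $\psi\in C_c^\infty(\R)$, then $\la(\si-\tanh\beta h)\psi(h),W\ra_d=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a regular field $V$, the vector $V^{(j)}=V-(\si_j-\tau_j)\sD_jV$ does not depend on $\si_j$. At time $0$, we thus have
\[
\frac1N\E[V\cdot LW]=\frac1N\sum_j\E\big[(\tau_j-\theta_j)V^{(j)}\cdot\sD_jW\big]-\mathcal E_N(V,W),
\]
where
\[
\mathcal E_N(V,W)=\frac1N\sum_j\E\big[(\si_j-\tau_j)^2\,\sD_jV\cdot\sD_jW\big].
\]
Since $\sum_j(V^{(j)}\cdot\sD_jW)^2\le CN$, the first term on the right side tends to zero. The form $\mathcal E_N$ is symmetric and nonnegative. Differentiating $\E[P_sV\cdot P_{t-s}W]$ and $\E|P_sV|^2$ in $s$ gives symmetry and contractivity. Strong continuity follows from $|LV|\le C\sqrt N$. This proves (1).

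If $|\sD F|^2\le C/N$ on $\cG$, then by Lemma~\ref{l.grad},
\[
\E[LP_sF]=\sum_j\E[(\tau_j-\theta_j)\sD_jP_sF]\to0 .
\]
Integrating in $s$, we get
\begin{equation}\label{e.stat}
\E F(\si(t))-\E F(\si(0))\to0 .
\end{equation}
By Lemma~\ref{l.grad}, the overlaps in (2) are within $o(1)$ of $R_d(V,P_{t-s}W)(\si(s))$ and $R_d(P_sV,P_tW)(\si(0))$ respectively. Lemma~\ref{l.regular}, \eqref{e.stat} and (1) now give (2). In particular,
\begin{equation}\label{e.increment}
\lim N^{-1}\E|V(\si(t))-V(\si(0))|^2=2\la V,V-P_tV\ra .
\end{equation}
A Lipschitz map multiplies the left side by at most a constant, and (3) follows by approximation.

For (4), let $W$ be regular. Decomposing $W_j$ as above shows that
\[
\big|\E R_d\big((\si-\tau)\psi(h),W\big)\big|\le C\,\mathcal E_N(W,W)^{1/2}+o(1).
\]
The integral of $\mathcal E_N(P_sW,P_sW)$ over $s\in[0,2u]$ is at most $C+o(1)$, with $C$ independent of $u$. Hence, for some $s\in[u,2u]$, we have $|\la(\si-\tau)\psi(h),P_sW\ra_d|\le Cu^{-1/2}$. As $u\to\infty$, the vector $P_sW$ converges to the projection of $W$ on the invariant vectors. Such projections are dense among invariant vectors.
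\end{proof}

We will use two consequences of the spectral theorem. First, $P_t$ converges strongly to the projection $\Pi$ on the invariant vectors. Second, $t\mapsto\la V,P_tW\ra$ has total variation at most $\|V\|\|W\|$. We set
\[
m=\Pi\si,\qquad q_d=\la m,m\ra_d,\qquad\cc_d(t)=\la\si,P_t\si\ra_d .
\]
The function $\cc_d$ is Lipschitz, and decreases from $\lambda_d$ to $q_d$.

\begin{lemma}[Fluctuation--dissipation relation]\label{l.FDT}
Let $V$ be regular, and let $a:[0,T]\to\R$ be Lipschitz. Then
\[
\lim\frac1N\,\E\sum_{(j,s):\,j\in I_d,\ 0<s\le T}a(s)\,\eps_j(s)\,V_j(\si(T))=\int_0^Ta(s)\,\d_s\la\si,P_{T-s}V\ra_d .
\]
\end{lemma}

\begin{proof}
We write $\eps_j(s)=(\si_j(s)-\si_j(s-))+(\si_j(s-)-\tau_j(s))$. The first part contributes $\E\int a(s)\,\d_sR_d(\si(s),V(\si(T)))$. After an integration by parts in $s$, Lemma~\ref{l.semigroup}(2) shows that this converges to the right side.

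Given that $j$ rings at time $s$, the conditional mean of $V_j(\si(T))$ given $(g,\si(s-))$ does not depend on $\si_j(s-)$. In the second part, we may therefore replace $\si_j(s-)$ with $\theta_j(s)$. The squares of these conditional means sum to $O(N)$, since $P_{s,T}V$ is regular. The second part is thus at most $C\int_0^T\delta_N(s)\,\d s$, which tends to zero.
\end{proof}

\subsection{The TAP equations}
We define
\[
\Delta_d=\xi_d(\lambda)-\xi_d(q),\qquad z=\nabla H(m)-\beta\,b(q)\,m .
\]
By Lemma~\ref{l.semigroup}(3), the vectors $\nabla H(m)$ and $z$ are invariant.

\begin{proposition}[TAP equations]\label{p.TAP}
For every stationary sequence and every $d$, the following holds under $\E_d$. Conditionally on $(\si,m,z)$, the variable $h$ is Gaussian with mean $z+\beta\Delta_d\si$ and variance $\Delta_d$. Moreover,
\[
m=\tanh(\beta z).
\]
Finally, if $q=0$, then $\lim N^{-1}\E H(\si(0))=\beta\xi(\lambda)$.
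\end{proposition}

\begin{proof}
Fix $T$ and $d$, a bounded regular field $W$, and a function $\psi(\si,h)$ which is smooth and compactly supported in $h$. Let $\psi'$ be its derivative in $h$. We denote by $\cF$ the $\si$-algebra generated by $g$ and by the trajectory up to time $0$. We set $\bar m=\E[\si(T)\mid\cF]$ and
\begin{gather*}
\Phi_i=\1_{i\in I_d}\,\psi(\si_i(T),h_i(T))\,W_i(\si(0)),\\
y_i=v_i(\si(T))-v_i(\bar m),\qquad Y=\sum_i\Phi_iy_i .
\end{gather*}
Let $S^-$ and $S$ be the martingales of Section~\ref{s.dyn} for the time intervals $(-t_N,0]$ and $(0,T]$. We integrate by parts in $g$, with the trajectory held fixed. Since $g\cdot y_i=h_i(T)-\partial_iH(\bar m)$, this gives
\begin{align}
\E\sum_i\Phi_i\big(h_i(T)-\partial_iH(\bar m)\big)
&=\E[S^-\cdot Y]+\E\sum_{i\in I_d}\psi\,\nabla_gW_i\cdot y_i\notag\\
&\quad+\E\sum_{i\in I_d}\psi'\,W_i\;v_i(\si(T))\cdot y_i+\E[S\cdot Y]\label{e.IBP}\\
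&\quad-\E\sum_{i,j}\Phi_i\,\partial_jv_i(\bar m)\cdot\nabla_g\bar m_j .\notag
\end{align}

\medskip
\noindent\emph{Step 1.} We show that the first two terms on the right side are $o(N)$.

Let $Y'$, $\Phi'$ and $y_i'$ be built from the copy $\si'$. In this step, $\si$ and $\si'$ are evaluated at time $T$. We apply Lemma~\ref{l.grad} conditionally on $\cF$, on the event $\cG$. It shows that $R(\si,\si')$, $R(\si,\bar m)$ and $R(\bar m,\si')$ are within $O(N^{-1/2})$ of $R(\bar m,\bar m)$ in $L^2$. It also shows that $R(\Phi,\si'-\bar m)$ and $R(\Phi',\si-\bar m)$ are $O(N^{-1/2})$ in $L^2$. By \eqref{e.cov2}, the product $Y\cdot Y'$ is a sum of four terms which cancel to leading order, and we obtain
\[
\E[(Y\cdot Y')^2\mid\cF]\le CN,\qquad\E[(y_i\cdot y_i')^2\mid\cF]\le C/N .
\]
The left sides are the squared Hilbert--Schmidt norms of $\E[YY^{\mathsf T}\mid\cF]$ and $\E[y_iy_i^{\mathsf T}\mid\cF]$, so they control the operator norms of these matrices. The vectors $S^-$ and $\nabla_gW_i$ are $\cF$-measurable, with $\E|S^-|^2\le CNt_N$ and $|\nabla_gW_i|\le C$. The two terms are therefore $O(t_N^{1/2}N^{3/4})$ and $O(N^{3/4})$.

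\medskip
\noindent\emph{Step 2.} We compute the remaining terms for fixed $T$.

Consider the regular fields $U=\1_{I_d}\psi(\si,h)W$ and $\dot U=\1_{I_d}\psi'(\si,h)W$, and let $\omega=\la W,W-P_TW\ra$. In the remaining terms, we replace $W(\si(0))$ with $W(\si(T))$, so that $\Phi$ becomes $U(\si(T))$. The expansions below show that the factors multiplying $W_i$ have a mean square over $i$ bounded by a constant $C_T$ that does not depend on $W$. By \eqref{e.increment}, the replacement costs at most $C_T\sqrt\omega$, after division by $N$.

By Lemma~\ref{l.semigroup}(2), we have
\begin{gather*}
R(\si(s),\si(T))\to\cc(T-s),\qquad R(\si(s),\bar m)\to\cc(T+s),\\
R_d\big(\si(s),U(\si(T))\big)\to r(s):=\la\si,P_{T-s}U\ra .
\end{gather*}
These convergences are uniform in $s\le T$, because the number of rings in a time interval is close to $N$ times its length. We may thus replace these overlaps with their limits inside sums over rings. After division by $N$, the left side of \eqref{e.IBP} converges to $\la h,U\ra-\la\nabla H(P_T\si),P_TU\ra$. The third term on the right side converges to $(\xi_d(\lambda)-\xi_d(\cc(2T)))\la\dot U,\1\ra$.

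For the fourth term, \eqref{e.cov2} shows that for $i\in I_d$, up to a negligible error,
\begin{align*}
S\cdot y_i&=\beta\sum_{(i,s)}\big[\xi_d(\cc(T-s))-\xi_d(\cc(T+s))\big]\eps_i(s)\\
&\quad+\frac\beta N\sum_{(j,s)}\si_i(s)\,\eps_j(s)\big[\xi_{d\,d(j)}(\cc(T-s))\,\si_j(T)-\xi_{d\,d(j)}(\cc(T+s))\,\bar m_j\big].
\end{align*}
The first sum runs over the rings of $i$, and the second over all rings. We multiply by $U_i(\si(T))/N$ and sum over $i$, which turns $\si_i(s)$ into $r(s)$. The part containing $\bar m_j$ is then a martingale with variance $O(1/N)$. Lemma~\ref{l.FDT} applies to the other two parts, with $V=U$ and $V=\si$. The fourth term thus contributes
\[
A_T=\beta\int_0^T\big[\xi_d(\cc(T-s))-\xi_d(\cc(T+s))\big]\,\d r(s)+\beta\int_0^Tr(s)\,\d_s\xi_d(\cc(T-s)).
\]

For the last term, \eqref{e.score} gives $\nabla_g\bar m_j=\E[(\si_j'(T)-\bar m_j)S'\mid\cF]$, where $S'$ is the analogue of $S$ for $\si'$. Let $l\in I_{d'}$, $B=R(\bar m,\si'(s))$ and $E=R(\si'(T)-\bar m,\si'(s))$. We differentiate \eqref{e.cov2} at $x=\bar m$ in the direction $\si'(T)-\bar m$. Up to errors as in \eqref{e.cov2}, we obtain
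\begin{multline*}
\sum_j(\si_j'(T)-\bar m_j)\,\partial_jv_i(\bar m)\cdot v_l(\si'(s))=\1_{i=l}\,\nabla\xi_d(B)\cdot E\\
+\frac{\si_i'(s)}N\Big[\big(\nabla\xi_{dd'}(B)\cdot E\big)\bar m_l+\xi_{dd'}(B)\big(\si_l'(T)-\bar m_l\big)\Big].
\end{multline*}
We replace $B$ and $E$ with their deterministic limits, multiply by $\beta\eps_l'(s)U_i(\si(T))/N$, and sum over $i$ and over the rings $(l,s)$ of $\si'$. The part containing $\1_{i=l}$ has mean zero, since $\si$ and $\si'$ are conditionally independent. In the other parts, $\si_i'(s)$ turns into $\la\si,P_{T+s}U\ra$. Those containing $\bar m_l$ are again martingales with variance $O(1/N)$. By Lemma~\ref{l.FDT}, the last term of \eqref{e.IBP} contributes $-B_T$, where
\[
B_T=\beta\sum_{d'}\int_0^T\la\si,P_{T+s}U\ra\,\xi_{dd'}(\cc(T+s))\,\d_s\cc_{d'}(T-s).
\]
Altogether, up to an error of at most $C_T\sqrt\omega$,
\begin{equation}\label{e.finiteT}
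\la h,U\ra-\la\nabla H(P_T\si),P_TU\ra=\big(\xi_d(\lambda)-\xi_d(\cc(2T))\big)\la\dot U,\1\ra+A_T-B_T .
\end{equation}

\medskip
\noindent\emph{Step 3.} We let $T\to\infty$.

Let $f\in C_c^\infty(\R^2)$. The invariant vector $f(m,z)$ is a limit in $\cH$ of bounded regular fields, obtained by replacing $m$ with $P_u\si$ and letting $u\to\infty$. Along this approximation, $\omega\to0$ and each term of \eqref{e.finiteT} converges. Hence \eqref{e.finiteT} holds exactly for $W=f(m,z)$ and every $T$.

Since $\nabla H(m)$ is invariant, the left side of \eqref{e.finiteT} tends to $\la h-\nabla H(m),U\ra$ as $T\to\infty$. The total variation of $r$ is bounded uniformly in $T$, and $\cc(T+s)\to q$ uniformly in $s$. Therefore
\begin{align*}
A_T&=\beta\xi_d(\lambda)r(T)-\beta\xi_d(\cc(T))r(0)-\beta\int_0^T\xi_d(\cc(T+s))\,\d r(s)\\
&\to\beta\Delta_d\la\si,U\ra .
\end{align*}
Similarly, $B_T\to\beta b_d(q)\la m,U\ra$. We have shown that
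\[
\E_d\big[(h-z-\beta\Delta_d\si)\,\psi(\si,h)\,f(m,z)\big]=\Delta_d\,\E_d\big[\psi'(\si,h)\,f(m,z)\big].
\]
This is Stein's characterization of the announced Gaussian law.

By Lemma~\ref{l.semigroup}(4), we have $\E_d[\si\mid h,m,z]=\tanh(\beta h)$. Let $\pi_\pm$ be the probabilities of $\si=\pm1$ given $(m,z)$. If $\Delta_d>0$, the Gaussian law shows that the odds of $\si=1$ given $(h,m,z)$ are $(\pi_+/\pi_-)e^{2\beta(h-z)}$. As they also equal $e^{2\beta h}$, we get $\E_d[\si\mid m,z]=\tanh(\beta z)$. If $\Delta_d=0$, then $h=z$ and the same conclusion holds. On the other hand, $\E_d[\si\mid m,z]=m$, because $\si-m$ is orthogonal to every $f(m,z)$. Hence $m=\tanh(\beta z)$.

\medskip
\noindent\emph{Step 4.} We compute the energy.

We repeat the integration by parts with $Y=v(\si(T))-v(\bar m)$, which gives
\[
\E[H(\si(T))-H(\bar m)]=\E[S^-\cdot Y]+\E[S\cdot Y]-\E\sum_jv_j(\bar m)\cdot\nabla_g\bar m_j .
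\]
The first term is $o(N)$, as in Step 1. For the other two, we argue as in Step 2, with \eqref{e.cov1} in place of \eqref{e.cov2}. The parts containing $\bar m_l$ are martingales, and Lemma~\ref{l.FDT} yields
\[
\lim\frac1N\E[H(\si(T))-H(\bar m)]=\beta\int_0^T\big[\nabla\xi(\cc(T-s))-\nabla\xi(\cc(T+s))\big]\cdot\d_s\cc(T-s).
\]
If $q=0$, the right side tends to $\beta\xi(\lambda)$ as $T\to\infty$. Moreover, $|H(\bar m)|\le K\sqrt N|\bar m|$, and $\|P_T\si\|\to0$. We conclude with \eqref{e.stat} applied to $F=H/N$.
\end{proof}

\section{Annealing down to the dynamical temperature}\label{s.main}

\begin{proposition}[No memory near equilibrium]\label{p.iso}
For every $\beta_1<\bd$ there is $\kappa_0>0$ with the following property. If a stationary sequence at inverse temperature $\beta\le\beta_1$ satisfies $\kappa:=\lim\kappa_N(t_N,\beta_{t_N})\le\kappa_0$, then $q=0$.
\end{proposition}

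\begin{proof}
\emph{Step 1.} We show that $q$ is small when $\kappa$ is small.

Under $Q_\beta$, for $i\in I_d$, the variable $\si_ih_i$ is Gaussian with mean $\beta\xi_d(\lambda)+o(1)$ and variance $\xi_d(\lambda)+o(1)$. By \eqref{e.transport}, for every $u\in\R$,
\[
\big|\E_d\,e^{\mathrm iu\si h}-e^{\mathrm iu\beta\xi_d(\lambda)-u^2\xi_d(\lambda)/2}\big|\le C|u|\sqrt\kappa .
\]
By Proposition~\ref{p.TAP}, under $\E_d$ the variable $\si h$ is the sum of $\si z$ and of an independent Gaussian with mean $\beta\Delta_d$ and variance $\Delta_d$. Dividing by the characteristic function of this Gaussian, we get
\[
\big|\E_d\,e^{\mathrm iu\si z}-e^{\mathrm iu\beta\xi_d(q)-u^2\xi_d(q)/2}\big|\le C|u|e^{Cu^2}\sqrt\kappa .
\]
We also have $q_d=\la\si,m\ra_d=\lambda_d\E_d\tanh(\beta\si z)$. By L\'evy's continuity theorem and compactness, $|q-\Psi_\beta(q)|$ tends to zero with $\kappa$, uniformly over stationary sequences with $\beta\le\beta_1$. For these values of $\beta$, the only fixed point of $\Psi_\beta$ is $0$. Using compactness again, $|q|$ tends to zero with $\kappa$, uniformly.

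\medskip
\noindent\emph{Step 2.} We show that if $q$ is small, then it vanishes.

Since $m=\tanh(\beta z)$ and $x\artanh x\ge x^2$, we have $\la m,\beta z\ra\ge\la m,m\ra$. That is,
\[
\sum_dq_d\big(1+\beta^2b_d(q)\big)\le\beta\la m,\nabla H(m)\ra .
\]
On $\cG$, every $x\in[-1,1]^N$ satisfies $x\cdot\nabla H(x)\le x\cdot\nabla^2H(0)x+K_0N^{-1/2}|x|^3$. We apply Lemma~\ref{l.gap} with $x=0$ and $w^0=\1$, and then Lemma~\ref{l.spec}(1). With probability tending to one, $\beta\nabla^2H(0)$ is at most the diagonal matrix $1+\beta^2b(0)-c/2$. We use these two bounds for $x=P_T\si$, whose self-overlap converges to $\cc(2T)$, and let $T\to\infty$. This gives
\[
\beta\la m,\nabla H(m)\ra\le\sum_dq_d\big(1+\beta^2b_d(0)-c/2\big)+C|q|^{3/2}.
\]
Since $|b(q)-b(0)|\le C|q|$, we obtain $|q|\le C|q|^{3/2}$, with $C$ uniform over $\beta\le\beta_1$. Together with Step 1, this proves the result.
\end{proof}

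\begin{proof}[Proof of Theorem~\ref{t.main}]
We write $\kappa_N(t)=\kappa_N(t,\beta_t)$ and
\[
\ell_N(t)=\big|\beta_t\mathsf v_N-N^{-1}\E H(\si(t))\big|\le C .
\]
By \eqref{e.KLkappa} and \eqref{e.transport}, it suffices to show that $\sup_{t\le T_N}\kappa_N(t)\to0$. We extend the schedule linearly up to time $2T_N$. Since $\kappa_N(0)=0$, Lemma~\ref{l.entropy} gives
\begin{equation}\label{e.budget}
\kappa_N(t)+\int_0^t\delta_N(s)^2\,\d s\le\frac\beta{T_N}\int_0^t\ell_N(s)\,\d s\le C .
\end{equation}
Call a time $t\le T_N$ \emph{good} if
\[
\delta_N(t)^2+\int_t^{t+\sqrt{T_N}}\delta_N(s)^2\,\d s\le T_N^{-1/4}.
\]
By \eqref{e.budget} and Markov's inequality, the times which are not good have measure $o(T_N)$.

Fix $\beta_1<\beta$, and let $\kappa_0$ be given by Proposition~\ref{p.iso}. Suppose that, along a subsequence, $\kappa_N$ reaches some level $\kappa_1\in(0,\kappa_0]$ before $\beta_t$ reaches $\beta_1$. Consider the first time at which this happens. By \eqref{e.budget}, there is $c>0$ such that $\ell_N\ge c$ on a set of earlier times of measure at least $cT_N$. We pick a good time $t_N$ in this set. Along a further subsequence, $\beta_{t_N}$ converges, and we obtain a stationary sequence with $\kappa\le\kappa_0$. Propositions~\ref{p.iso} and~\ref{p.TAP} then give $\lim\ell_N(t_N)=0$, a contradiction.

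Hence $\kappa_N\to0$ uniformly on $\{t:\beta_t\le\beta_1\}$. By Lemma~\ref{l.entropy}, $\kappa_N$ increases by at most $C(\beta-\beta_1)$ over the remaining times. We let $\beta_1\uparrow\beta$.
\end{proof}

\section{Failure of annealing below the dynamical temperature}\label{s.sharp}

We first show that the dynamics has no preferred direction.

\begin{lemma}[No bias]\label{l.nobias}
For fixed $T$ and a fixed schedule, $\E\big|\E[\si(T)\mid g]\big|^2=o(N)$.
\end{lemma}

\begin{proof}
Let $g$ and $g'$ be standard Gaussian vectors with correlation $\rho\in[0,1]$. Let $\si$ and $\si'$ be conditionally independent runs with these two disorders, started from independent configurations. We set
\[
o_\rho(s,s')=\E R(\si(s),\si'(s')),\qquad M_\rho=\sup_{s,s'\le T}|o_\rho(s,s')| .
\]
By sign symmetry, $M_0=0$. As in Lemma~\ref{l.regular}(2), the overlap $R(\si(s),\si'(s'))$ has variance $O(1/N)$. Gaussian interpolation and \eqref{e.score} give
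\[
\partial_\rho o_\rho(s,s')=\E\big[R(\si(s),\si'(s'))\;S_{0,s}\cdot S'_{0,s'}\big].
\]
Given $(g,g')$, the martingales $S$ and $S'$ are independent and centered. Their scalar product thus has mean zero. By \eqref{e.cov2} and $\nabla\xi(0)=0$, its second moment is at most
\[
C\sum_{i,j}\int_0^T\!\!\int_0^T\E\big[(v_i(\si(u))\cdot v_j(\si'(u')))^2\big]\,\d u\,\d u'\le C(NM_\rho^2+1).
\]
By the Cauchy--Schwarz inequality, $|\partial_\rho o_\rho|\le C(M_\rho+N^{-1/2})$. Gronwall's lemma gives $M_1=O(N^{-1/2})$, which implies the claim.
\end{proof}

We next build an approximate TAP solution out of a configuration $\si$. We start from $m^{-1}=0$, $m^0=\si$ and $q^0=\lambda$, and iterate
\[
z^n=\nabla H(m^n)-\beta b(q^n)m^{n-1},\qquad m^{n+1}=\tanh(\beta z^n),\qquad q^{n+1}=\Psi_\beta(q^n).
\]
The fields $m^n$ and $z^n$ are regular, and $q^n$ decreases to $q^+(\beta)$. We set $\gamma_d^n=\beta^2\xi_d(q^n)$.

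\begin{proposition}[State evolution]\label{p.SE}
Under $Q_\beta$, for all $n$ and $d$, the empirical law of $(\beta\si_iz_i^0,\dots,\beta\si_iz_i^n)_{i\in I_d}$ converges in probability, in the Wasserstein distance $W_2$, to the Gaussian law with means $\gamma_d^l$ and covariances $\gamma_d^{\max(l,l')}$.
\end{proposition}

\begin{proof}
We use the state evolution theorem for multi-species Hamiltonians \cite[Theorem~2]{HSalg}. It applies to iterations $\tilde z^l=\nabla\tilde H(m^l)-\mathsf b^lm^{l-1}$, where $\tilde H$ is centered with covariance $N\xi(R)$, the vector $m^l$ is a species-dependent Lipschitz function of $\tilde z^{l-1}$, and $\mathsf b^l_d$ is the limit of
\[
\sum_{d'}\xi_{dd'}(R(m^l,m^{l-1}))\,\frac1N\sum_{j\in I_{d'}}\frac{\partial m_j^l}{\partial\tilde z_j^{l-1}} .
\]
It states that the empirical law of $(\tilde z_i^l)_{l\le n}$ over $i\in I_d$ converges to a centered Gaussian law, whose covariances are the limits of $\xi_d(R(m^l,m^{l'}))$.

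By symmetry, we may take $\si=\1$. By \eqref{e.cov1}, planting adds $\beta\xi_{d(i)}(R(x,\1))+O(1/N)$ to $\partial_iH(x)$. The terms with repeated indices in $\tilde H$ change the gradient by $o(\sqrt N)$, uniformly on the cube. The announced law is that of a Brownian motion $X$ with unit drift, sampled at the times $\gamma_d^l$. For $\gamma\le\gamma'$, it satisfies $\E\tanh X_\gamma=\E[\tanh X_\gamma\tanh X_{\gamma'}]=\phi(\gamma)$. By induction, $R(m^l,m^{l'})\to q^{\max(l,l')}$ and $\mathsf b^l=\beta b(q^l)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
By \eqref{e.KLkappa} and Lemma~\ref{l.stable}, it suffices to prove the following. For each stable $\beta>\bd$, there is $\kappa_1>0$ such that $\liminf_N\kappa_N(T,\beta)\ge\kappa_1$ for every $T$ and every schedule.

Let $q=q^+(\beta)\ne0$, and let $c$, $\eps_0$ and $\chi$ be as in Lemma~\ref{l.gap}. We choose the following parameters, in this order:
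\begin{itemize}
\item $a>0$, small in terms of $\eps_0$;
\item the integer $k$ given by Lemma~\ref{l.spec}(2), for this $a$ and with $c/2$ in place of $\eps$;
\item $\eta>0$, small in terms of $k$, $c$, $\eps_0$ and $q$;
\item $\eps>0$, small in terms of $\eta$.
\end{itemize}
None of them depends on $T$ or on the schedule.

\medskip
\noindent\emph{Step 1.} We extract an approximate TAP solution from $\si(T)$.

By Proposition~\ref{p.SE}, the normalized norms of $m^n-m^{n-1}$ and $z^n-z^{n-1}$ under $Q_\beta$ tend to zero as $N\to\infty$ and then $n\to\infty$. We can thus fix $n$ such that the field $m=m^n$ satisfies the following bounds, with $\eps/2$ in place of $\eps$, with $Q_\beta$-probability tending to one:
\begin{gather}
\big|\artanh m+\beta^2b(q)m-\beta\nabla H(m)\big|\le\eps\sqrt N,\label{e.approxTAP}\\
|R(m,m)-q|+|R(m,\si)-q|+|R(1-m^2,1-m^2)-\chi|\le\eps .\label{e.approxlaw}
\end{gather}
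These quantities are built from regular fields, since $\artanh m=\beta z^{n-1}$. By \eqref{e.transport} and Lemma~\ref{l.regular}(2), there is $\kappa_1>0$, independent of $T$ and of the schedule, with the following property. If $\kappa_N(T,\beta)\le\kappa_1$ along a subsequence, then \eqref{e.approxTAP} and \eqref{e.approxlaw} hold at $(g,\si(T))$ with probability tending to one. We assume that this is the case, and derive a contradiction.

\medskip
\noindent\emph{Step 2.} We produce many solutions at mutual distance $\eta\sqrt N$.

We extend the schedule by $\beta_t=0$ on $[-T_0,0]$, which does not change the law of $(g,\si(T))$. Consider two runs which coincide up to time $s$ and are conditionally independent afterwards. Let $m$ and $m'$ be the values of the field at their endpoints. The function $f_N(s)=N^{-1}\E|m-m'|^2$ is continuous, and $f_N(T)=0$.

The dynamics at $\beta=0$ has spectral gap one. By Lemma~\ref{l.nobias}, we get
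\[
N^{-1}\E\big|\E[\si(T)\mid g,\si(-T_0)]\big|^2\le e^{-2T_0}+o(1).
\]
For $s=-T_0$, this and \eqref{e.approxlaw} yield
\[
N^{-1}\E[\si(T)\cdot(m-m')]\ge\sum_dq_d-D\eps-e^{-T_0}-o(1).
\]
Hence $f_N(-T_0)>\eta^2$ if $T_0$ and $N$ are large, and there is $s_N$ such that $f_N(s_N)=\eta^2$.

We now branch $2k$ runs at time $s_N$, and denote by $x^1,\dots,x^{2k}$ the values of $m$ at their endpoints. By Lemmas~\ref{l.grad} and~\ref{l.regular}, all their overlaps concentrate. The mean of $R(x^l,x^{l'})$ depends only on whether $l=l'$. With probability tending to one, all the mutual distances are therefore $(\eta+o(1))\sqrt N$, and the vectors $u^l=x^{2l}-x^{2l-1}$, for $l\le k$, have Gram matrix $\eta^2N(\mathrm{Id}+o(1))$.

\medskip
\noindent\emph{Step 3.} We contradict the spectral gap.

Let $y_i$ be the minimum of $1-a$ and of the distance from $0$ to the convex hull of $\{x_i^1,\dots,x_i^{2k}\}$. We set $w_i^0=1-y_i^2\in[a,1]$. On this convex hull, the derivative of $\artanh$ is at least $1/w_i^0$. We also have
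\[
\big|y_i-|x_i^1|\big|\le a+\sum_l|x_i^l-x_i^1| .
\]
By \eqref{e.approxlaw} and the choice of the parameters, Lemma~\ref{l.gap} applies to $(x^1,w^0)$. Let $w$ be the vector it provides.

We subtract \eqref{e.approxTAP} at $x^{2l-1}$ from \eqref{e.approxTAP} at $x^{2l}$, and take the scalar product with $u^l$. On $\cG$, the Hessian of $H$ on the segment between these two points is within $C\eta$ of $\nabla^2H(x^1)$. Thus
\[
\sum_i\big(1/w_i^0+\beta^2b_{d(i)}(q)\big)(u_i^l)^2\le\beta\,u^l\cdot\nabla^2H(x^1)u^l+C(\eta^3+\eps\eta)N,
\]
where $C$ depends only on $\beta$ and $K_0$. By Lemma~\ref{l.gap} and the choice of $\eta$ and $\eps$, we deduce that
\[
u^l\cdot\big(\beta\nabla^2H(x^1)-\Lambda(x^1,w)\big)u^l\ge\tfrac34c\,\eta^2N\qquad\text{for every }l\le k .
\]
This matrix has bounded norm, and the vectors $u^l/(\eta\sqrt N)$ are asymptotically orthonormal. The sum of its $k$ largest eigenvalues is therefore at least $3ck/4-o(1)$. This contradicts Lemma~\ref{l.spec}(2).
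\end{proof}

\end{document}
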